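\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\la}{\lambda}
\newcommand{\wt}{\widetilde}
\newcommand{\C}{\mathbb C}
\numberwithin{equation}{section}

\begin{document}
\title{Schur $Q$-functions and Horn inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that Schur's $Q$-function $Q_\nu$ occurs in the product $Q_\la Q_\mu$ if and only if the ordinary Littlewood-Richardson coefficient of the three doubled partitions is nonzero. The nonvanishing of shifted Littlewood-Richardson coefficients is therefore governed by the classical Horn inequalities, and it can be decided in deterministic time polynomial in $|\nu|$. As an application, we determine which Schur functions occur in an arbitrary Schur $P$-function. This gives the constituents of the tensor product of the basic spin module of the symmetric group with any spin module.
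\end{abstract}

\section{Introduction}
The Littlewood-Richardson coefficients, defined by $s_\alpha s_\beta=\sum_\gamma c^\gamma_{\alpha\beta}s_\gamma$, are tensor product multiplicities for the general linear group and intersection numbers on Grassmannians. The question of which of them are nonzero has a complete answer. By the theorems of Klyachko \cite{Kly} and Knutson and Tao \cite{KT}, $c^\gamma_{\alpha\beta}\neq0$ exactly when $\alpha,\beta,\gamma$ are the spectra of Hermitian matrices $A$, $B$, $A+B$. This condition is expressed by Horn's linear inequalities \cite{F}, and it can be tested by linear programming \cite{DM, MNS}.

In the spin theory the Schur functions are replaced by Schur's functions $Q_\xi$ and $P_\xi=2^{-l(\xi)}Q_\xi$, indexed by strict partitions. There are two basic families of coefficients,
\begin{align}\label{e:fg}
P_\la P_\mu=\sum_\nu f^\nu_{\la\mu}P_\nu,\qquad P_\xi=\sum_\la g_{\xi\la}s_\la .
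\end{align}
Up to powers of $2$, the shifted Littlewood-Richardson coefficients $f^\nu_{\la\mu}$ are tensor product multiplicities for the queer Lie superalgebra \cite{Se} and intersection numbers on Lagrangian and maximal orthogonal Grassmannians \cite{P}. The Stembridge coefficients $g_{\xi\la}$ decompose tensor products with the basic spin module of the symmetric group \cite{St}. They also give the constant terms of the spin Kostka polynomials of Wan and Wang \cite{WW}. Stembridge \cite{St} showed that both families count marked tableaux subject to a lattice condition. More recently, Jing and Liu \cite{JL} found an iterative formula for $g_{\xi\la}$ and evaluated it when $\xi$ has two rows. These rules do not readily tell when a coefficient is zero.

The theory of Knutson and Tao does not carry over directly, since the naive saturation property fails for $f^\nu_{\la\mu}$ (Example \ref{x:sat}). See \cite{RYY} for a discussion of saturation and complexity in this setting. Purbhoo and Sottile \cite{PS} characterized nonvanishing by an exponentially large recursive family of inequalities, which count the cells of a shifted diagram that survive the deletion of certain rows and columns. Belkale and Kumar \cite{BK1} obtained necessary conditions of a different kind from geometric invariant theory. Pak and Robichaux \cite{PR} gave a randomized polynomial time test for all Schubert coefficients of classical type.

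The aim of this paper is to reduce the spin problem to the classical one. The \emph{double} of a strict partition $\la$ of length $l$ is the partition
\[
\wt\la=(\la_1,\ldots,\la_l\mid\la_1-1,\ldots,\la_l-1)
\]
of $2|\la|$, written in Frobenius notation. We prove that
\begin{align}
f^\nu_{\la\mu}\neq0\quad&\Longleftrightarrow\quad c^{\wt\nu}_{\wt\la\wt\mu}\neq0,\label{e:main1}\\
g_{\xi\la}\neq0\quad&\Longleftrightarrow\quad c^{\wt\xi}_{\la\la'}\neq0,\label{e:main2}
\end{align}
with no restriction on the shapes. The implications from left to right are known. They follow from \cite{BK1, BK2}, and Nguyen \cite{N} proved the inequality $g_{\xi\la}\leq c^{\wt\xi}_{\la\la'}$ combinatorially. Isotropic and ordinary Schubert problems with a single solution were compared in \cite{BKR, R}. Our contribution is the converse, which we have not found in the literature.

The method descends from Schofield's work on general representations of quivers \cite{Sc} and Belkale's proof of Horn's conjecture \cite{B}. When a Schubert problem has no solution, one passes to the kernel of a suitable tangent vector and obtains a smaller problem. For a Grassmannian the tangent vector is a linear map, and one can shrink its source while leaving its target alone. For the Lagrangian Grassmannian it is a quadratic form, so both sides shrink at once. The resulting inequality is of the cell-counting kind found in \cite{PS}, and it differs from a Horn inequality by a mixed term that pairs a subspace with its quotient. The new step is to show that this term has the right sign when the subspace is minimal.

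As consequences we obtain a description of both supports by Horn inequalities and by sums of Hermitian matrices, a saturation property in terms of doubles, and a semigroup property. We also obtain a deterministic polynomial time algorithm that decides whether a coefficient is $0$, $1$ or larger. To our knowledge, no such algorithm was known even for vanishing.

The paper has three further sections. Section \ref{S:geom} recalls the realizations of Schur functions and Schur $Q$-functions as Schubert classes and translates them into linear algebra. In Section \ref{S:main} we prove \eqref{e:main1} for any number of factors (Theorem \ref{t:main}) and derive its consequences. In Section \ref{S:MT} we prove \eqref{e:main2} and apply it to spin modules.

\section{Geometric realization of Schur functions and Schur $Q$-functions}\label{S:geom}

We follow \cite{M} for partitions and symmetric functions. Thus $|\la|$, $l(\la)$ and $\la'$ denote the weight, the length and the conjugate of $\la$. All vector spaces are complex and finite dimensional, and $S^2U$ is the space of symmetric tensors in $U\otimes U$.

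Fix a positive integer $N$. For a strict partition $\la$ with $\la_1\leq N$, let $\la^\vee$ be the strict partition whose parts are the elements of $\{1,\ldots,N\}$ that are not parts of $\la$. Set
\[
X_\la=\{\la_1,\la_2,\ldots\}\cup\{-\la^\vee_1,-\la^\vee_2,\ldots\}=\{x_1>x_2>\cdots>x_N\}.
\]
Put $\epsilon(x)=1$ for $x>0$ and $\epsilon(x)=0$ otherwise.

\begin{prop}\label{p:double}
The partition $\wt\la$ has at most $N$ parts, and for $1\leq j\leq N$,
\begin{align}\label{e:double}
\wt\la_j=\#\{y\in X_\la\mid x_j+y>0\}+\epsilon(x_j).
\end{align}
Moreover, $\wt\la$ and $\wt{\la^\vee}$ are complementary in the $N\times(N+1)$ rectangle.
\end{prop}
\begin{proof}
The set $D=\{(j,k)\mid x_j+x_k>0\}$ is a symmetric Young diagram with $l(\la)$ diagonal cells. For $j\leq l(\la)$, its cells $(j,k)$ with $k\geq j$ correspond to the $\la_j$ elements of $X_\la$ of absolute value at most $\la_j$. Hence
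$D=(\la_1-1,\la_2-1,\ldots\mid\la_1-1,\la_2-1,\ldots)$. Adding a cell to each of its first $l(\la)$ rows gives $\wt\la$, which proves \eqref{e:double}. The last assertion follows because $X_{\la^\vee}=-X_\la$ and $x+y\neq0$ for all $x,y\in X_\la$.
\end{proof}

Let $Gr(N,N+M)$ be the Grassmannian and $LG(N,2N)$ the Lagrangian Grassmannian. Their Schubert classes are written $\tau_\alpha$ and $\sigma_\la$ respectively, where $\alpha$ lies in the $N\times M$ rectangle and $\la$ is strict with $\la_1\leq N$. The assignments
\begin{align}\label{e:hom}
s_\alpha\mapsto\tau_\alpha,\qquad Q_\la\mapsto\sigma_\la,
\end{align}
with all other basis elements sent to zero, are ring homomorphisms. The second statement is a theorem of Pragacz \cite{P}. Poincar\'e duality pairs $\tau_\alpha$ with the class of the complementary partition, and $\sigma_\la$ with $\sigma_{\la^\vee}$.

Let $X\subset\mathbb Z$ have cardinality $\dim U$. A \emph{weighted flag} on $U$ with weights $X$ is a decreasing filtration $(U_x)_{x\in\mathbb Z}$ that admits an \emph{adapted basis} $(e_x)_{x\in X}$, meaning that
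\[
U_x=\operatorname{span}\{e_y\mid y\geq x\}\quad\text{for all }x.
\]
For fixed $X$, these filtrations form the variety $Fl(U)$ of complete flags.

Fix $m\geq1$. A \emph{flagged space} is a space $U$ with $m$ weighted flags $(U^i_x)$, $1\leq i\leq m$. Its \emph{type} is the tuple of weight sets $(X^1(U),\ldots,X^m(U))$. A subspace $K\subset U$ and the quotient $U/K$ inherit weighted flags, by taking intersections and images. For each $i$ there is an adapted basis of $U$ containing a basis of $K$, so $X^i(U)$ is the disjoint union of $X^i(K)$ and $X^i(U/K)$.

For flagged spaces $U$ and $W$, define
\begin{align*}
Z^i(U,W)&=\sum_{x+y>0}U^i_x\otimes W^i_y,\qquad Z^i(U)=Z^i(U,U)\cap S^2U,\\
H^i(W,U)&=\{\psi\in\operatorname{Hom}(W,U)\mid\psi(W^i_y)\subset U^i_{y+1}\text{ for all }y\}.
\end{align*}
The dimensions of these spaces depend only on the types. In an adapted basis, $Z^i(U)$ is spanned by the symmetric products $e_xe_y$ with $x+y>0$. It follows that
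\begin{align}\label{e:restrict}
Z^i(U)\cap S^2K=Z^i(K)\qquad\text{for }K\subset U.
\end{align}
The space of \emph{relations} of $U$ is
\[
R(U)=\{(\pi^1,\ldots,\pi^m)\mid\pi^i\in Z^i(U),\ \pi^1+\cdots+\pi^m=0\}.
\]
We call the pair $(U,W)$ \emph{transverse} if the sum of the subspaces $H^i(W,U)$ is direct. For fixed types, transversality is an open condition on the flags, and $\dim R(U)$ is upper semicontinuous.

Let $E$ be a flagged space of dimension $N$ with $X^i(E)=\{x^i_1>\cdots>x^i_N\}$. The \emph{position} of an $r$-dimensional subspace $U\subset E$ is the tuple $(I^1,\ldots,I^m)$, where
\[
I^i=\{j\mid x^i_j\in X^i(U)\}.
\]
The subspaces with a given $I^i$ form a Schubert cell of $Gr(r,N)$ for the $i$th flag. A tuple of $r$-element subsets of $\{1,\ldots,N\}$ is called \emph{feasible} if the product of the corresponding Schubert classes is nonzero.

\begin{prop}\label{p:kleiman}
There is a dense open set $\mathcal O\subset Fl(E)^m$ such that, for flags in $\mathcal O$:

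$(1)$ the positions of the subspaces of $E$ are exactly the feasible tuples;

$(2)$ the pair $(U,E/U)$ is transverse for every subspace $U\subset E$.
\end{prop}
\begin{proof}
There are finitely many tuples of Schubert cells. By Kleiman's theorem \cite{Kle}, for general flags all their intersections are transverse, and such an intersection is nonempty exactly when the tuple is feasible. The $i$th cell through $U$ is an orbit of the stabilizer of the $i$th flag. Its tangent space therefore consists of the maps $U\to E/U$ that preserve the $i$th filtration. The annihilator of this space under the trace pairing is $H^i(E/U,U)$, which gives (2).
\end{proof}

We use the solution of Horn's problem in the following form.

\begin{prop}\cite{B, Kly, KT}\label{p:horn}
Let $\alpha^1,\ldots,\alpha^m$ lie in the $N\times M$ rectangle. Then $\tau_{\alpha^1}\cdots\tau_{\alpha^m}\neq0$ in $H^*(Gr(N,N+M))$ if and only if
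\[
\sum_{i=1}^m\sum_{j\in I^i}\alpha^i_j\leq rM
\]
for all $1\leq r\leq N$ and all feasible tuples of $r$-element subsets of $\{1,\ldots,N\}$.
\end{prop}

For the Lagrangian Grassmannian we need only the standard tangent space criterion.

\begin{prop}\cite{BK1, PS}\label{p:tangent}
Let $\la^1,\ldots,\la^m$ be strict partitions with parts at most $N$. Then $\sigma_{\la^1}\cdots\sigma_{\la^m}\neq0$ in $H^*(LG(N,2N))$ if and only if some flagged space $E$ of type $(X_{\la^1},\ldots,X_{\la^m})$ has $R(E)=0$.
\end{prop}
\begin{proof}
We explain how the criterion takes this form. Give $\C^{2N}$ a basis $e_{\pm1},\ldots,e_{\pm N}$ in which the symplectic form pairs $e_x$ only with $e_{-x}$. Let $B$ be the Borel subgroup preserving the spans of $\{e_y\mid y\geq x\}$. The Schubert cell of $\la$ is the $B$-orbit of $E=\operatorname{span}\{e_x\mid x\in X_\la\}$.

The cotangent space of $LG(N,2N)$ at $E$ is $S^2E$. For $x,y\in X_\la$, the group $B$ moves $e_x$ in the direction $e_{-y}$ exactly when $-y>x$. Hence the conormal space of the cell is spanned by the $e_xe_y$ with $x+y>0$. The stabilizer of $E$ acts on $S^2E$ through the full group $GL(E)$. So the conormal spaces of the translates of the $i$th cell through $E$ are the spaces $Z^i(E)$, for arbitrary flags on $E$.

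By the criterion in \cite{BK1, PS}, the product is nonzero if and only if the cells have translates through $E$ that are transverse at $E$. This means $R(E)=0$.
\end{proof}

\section{Shifted Littlewood-Richardson coefficients and flagged spaces}\label{S:main}

For flagged spaces $U$ and $W$, consider the integers
\begin{align*}
d(U)&=\dim S^2U-\sum_i\dim Z^i(U),\\
d(U,W)&=\dim (U\otimes W)-\sum_i\dim Z^i(U,W).
\end{align*}
Suppose that $E$ has type $(X_{\la^1},\ldots,X_{\la^m})$ and that $U\subset E$ has dimension $r$ and position $(I^1,\ldots,I^m)$. Counting in adapted bases gives
\[
2\dim Z^i(U)+\dim Z^i(U,E/U)=\sum_{x\in X^i(U)}\big(\#\{y\in X_{\la^i}\mid x+y>0\}+\epsilon(x)\big).
\]
By \eqref{e:double} we obtain
\begin{align}\label{e:slope}
2d(U)+d(U,E/U)=r(N+1)-\sum_{i=1}^m\sum_{j\in I^i}\wt{\la^i}_j .
\end{align}
The right side is the difference of the two sides of a Horn inequality for the doubles. When a product vanishes, we shall find a subspace for which the first term on the left is negative and the second is nonpositive.

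\begin{defn}
A flagged space $U$ is \emph{general} if $\dim R(U)$ is minimal among the flagged spaces of its type. A type is \emph{dependent} if every flagged space of that type has a nonzero relation.
\end{defn}

By semicontinuity, the general flagged spaces of a given type form a dense open subset of $Fl(U)^m$. For the same reason, a type is dependent as soon as nonzero relations exist on a dense subset. The type of the zero space is not dependent.

We regard bilinear forms as linear functions on tensor products. The next result shows that relations are supported on the kernels of certain forms.

\begin{prop}\label{p:kernel}
Let $U,W$ be flagged spaces, let $b$ be a bilinear form on $U\times W$, and put $K=\{u\in U\mid b(u,W)=0\}$. Assume one of the following:

$(a)$ $W=U$ is general, and $b$ is symmetric and vanishes on every $Z^i(U)$;

$(b)$ $(U,W)$ is transverse, and $b$ vanishes on every $Z^i(U,W)$.

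\noindent Then every relation of $U$ belongs to $R(K)$.
\end{prop}
\begin{proof}
Let $(\pi^1,\ldots,\pi^m)\in R(U)$. Define $\psi^i:W\to U$ by contracting the first factor of $\pi^i$ with $b$:
\[
\psi^i(w)=\big(b(\,\cdot\,,w)\otimes1\big)\pi^i .
\]
It suffices to prove that every $\psi^i$ is zero. Indeed, the functionals $b(\,\cdot\,,w)$ span the annihilator of $K$, so $\psi^i=0$ means $\pi^i\in K\otimes U$. As $\pi^i$ is symmetric, it then lies in $S^2K$, and so in $Z^i(K)$ by \eqref{e:restrict}.

Assume (a). Fix $i$ and $\eta\in\operatorname{End}(U)$. Move the $i$th flag by $e^{t\eta}$ and keep the other flags fixed. The relation space of the moved flags is isomorphic to the kernel of
\[
\bigoplus_jZ^j(U)\longrightarrow S^2U,\qquad (z^j)\longmapsto(e^{t\eta}\otimes e^{t\eta})z^i+\sum_{j\neq i}z^j .
\]
Since $U$ is general, this map has constant rank near $t=0$. Hence the given relation extends to a holomorphic family $(\pi^j(t))$ in its kernel. The form $b$ vanishes on each $Z^j(U)$, so
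\[
b\big((e^{t\eta}\otimes e^{t\eta})\pi^i(t)\big)=0.
\]
Differentiate at $t=0$. The derivative of $\pi^i(t)$ lies in $Z^i(U)$ and contributes nothing. Since $b$ and $\pi^i$ are symmetric, we are left with
\[
2b\big((1\otimes\eta)\pi^i\big)=0.
\]
Taking $\eta(v)=\ell(v)u$ with $\ell\in U^*$ and $u\in U$, this reads $\ell(\psi^i(u))=0$. Thus $\psi^i=0$.

Assume (b). In a basis of $U$ adapted to the $i$th flag, write
\[
\pi^i=\sum_{x+x'>0}a_{xx'}\,e_x\otimes e_{x'}.
\]
Let $w\in W^i_y$. Then $b(e_x,w)=0$ whenever $x+y>0$. So only terms with $x\leq-y$ contribute to $\psi^i(w)$, and these have $x'>y$. Therefore $\psi^i\in H^i(W,U)$. Also $\sum_i\psi^i=0$, because $\sum_i\pi^i=0$. Transversality now forces $\psi^i=0$ for all $i$.
\end{proof}

The flags induced on $K$ may be special, so a relation on $K$ does not by itself show that the type of $K$ is dependent. We deal with this by moving the flags.

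\begin{prop}\label{p:descent}
In either case of Proposition \ref{p:kernel}, if the type of $U$ is dependent, then so is the type of $K$.
\end{prop}
\begin{proof}
Embed $GL(K)$ in $GL(U)$ by letting it act trivially on a fixed complement of $K$. For $h=(h_1,\ldots,h_m)\in GL(K)^m$, let $U_h$ be the space $U$ with its $i$th flag moved by $h_i$. In case (b) the flags on $W$ stay fixed. The induced flags on $K$ are moved by the $h_i$ and keep their weights. Call the resulting flagged space $K_h$.

We have $h_iu-u\in K$ for all $u\in U$. Hence $b$ is invariant under $h_i\otimes h_i$ in case (a), and under $h_i\otimes1$ in case (b). So $b$ satisfies the same vanishing hypothesis for $U_h$.

The other hypothesis, that $U_h$ is general or that $(U_h,W)$ is transverse, is open in $h$ and holds at $h=1$. It therefore holds on a dense open subset of $GL(K)^m$. For $h$ in this subset, $R(U_h)\neq0$ because the type is dependent, and so $R(K_h)\neq0$ by Proposition \ref{p:kernel}. Since $GL(K)^m$ is transitive on $Fl(K)^m$, the flags of these $K_h$ form a dense subset of $Fl(K)^m$.
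\end{proof}

We can now compare the two Schubert problems.

\begin{thm}\label{t:schubert}
Let $\la^1,\ldots,\la^m$ be strict partitions with parts at most $N$. The following are equivalent:

$(1)$ $\sigma_{\la^1}\cdots\sigma_{\la^m}\neq0$ in $H^*(LG(N,2N))$;

$(2)$ for all $1\leq r\leq N$ and all feasible tuples of $r$-element subsets of $\{1,\ldots,N\}$,
\[
\sum_{i=1}^m\sum_{j\in I^i}\wt{\la^i}_j\leq r(N+1);
\]

$(3)$ $\tau_{\wt{\la^1}}\cdots\tau_{\wt{\la^m}}\neq0$ in $H^*(Gr(N,2N+1))$.
\end{thm}
\begin{proof}
Conditions (2) and (3) are equivalent by Proposition \ref{p:horn}. Let $E$ have type $(X_{\la^1},\ldots,X_{\la^m})$, and let $\mathcal O$ be as in Proposition \ref{p:kleiman}.

Suppose that (1) holds. By Proposition \ref{p:tangent} and semicontinuity, we can choose flags in $\mathcal O$ with $R(E)=0$. Any feasible tuple is the position of some $U\subset E$. The spaces $Z^i(U)$ are linearly independent in $S^2U$, so $d(U)\geq0$.

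Let $U\cdot E\subset S^2E$ be the span of the products $uv$ with $u\in U$ and $v\in E$. The spaces $Z^i(E)\cap(U\cdot E)$ are also linearly independent. In adapted bases we see that their dimensions are $\dim Z^i(U)+\dim Z^i(U,E/U)$, while
\[
\dim (U\cdot E)=\dim S^2U+\dim(U\otimes E/U).
\]
Hence $d(U)+d(U,E/U)\geq0$. Adding the two inequalities and using \eqref{e:slope}, we get (2).

Conversely, suppose that (1) fails. By Proposition \ref{p:tangent} the type of $E$ is dependent. Consider all pairs $(F,U)$, where $F\in\mathcal O$ and $U\subset E$ is a subspace whose type with respect to $F$ is dependent. Choose such a pair with $r=\dim U$ minimal. Then $r\geq1$.

We may assume that $U$ is general. To see this, move $F$ by $GL(U)^m$, acting trivially on a complement of $U$. This does not change the type of $U$. The conditions that the moved flags lie in $\mathcal O$ and that they make $U$ general define two nonempty open subsets of $GL(U)^m$, and these subsets meet.

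We claim that
\begin{align}\label{e:signs}
d(U)<0,\qquad d(U,E/U)\leq0.
\end{align}
If $d(U)\geq0$, then the addition map $\bigoplus_iZ^i(U)\to S^2U$ is not surjective, since it has a nonzero kernel. So there is a nonzero symmetric form $b$ vanishing on all $Z^i(U)$, and we are in case (a) of Proposition \ref{p:kernel}.

If $d(U,E/U)>0$, then the spaces $Z^i(U,E/U)$ do not span $U\otimes E/U$. So a nonzero bilinear form $b$ vanishes on all of them. The pair $(U,E/U)$ is transverse because $F\in\mathcal O$, and we are in case (b).

In both cases the kernel $K$ of $b$ is a proper subspace of $U$, and its type is dependent by Proposition \ref{p:descent}. The pair $(F,K)$ then contradicts the minimality of $r$. This proves \eqref{e:signs}.

The position of $U$ is feasible by Proposition \ref{p:kleiman}. By \eqref{e:slope} and \eqref{e:signs}, it violates the inequality in (2).
\end{proof}

In terms of symmetric functions, the theorem reads as follows.

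\begin{thm}\label{t:main}
Let $\la^1,\ldots,\la^k$ and $\nu$ be strict partitions. Then $Q_\nu$ occurs in $Q_{\la^1}\cdots Q_{\la^k}$ if and only if $s_{\wt\nu}$ occurs in $s_{\wt{\la^1}}\cdots s_{\wt{\la^k}}$. In particular,
\[
f^\nu_{\la\mu}\neq0\quad\Longleftrightarrow\quad c^{\wt\nu}_{\wt\la\wt\mu}\neq0 .
\]
\end{thm}
\begin{proof}
Both coefficients vanish unless $|\nu|=\sum_i|\la^i|$, so assume this equality. Take $N$ at least as large as all the parts. By \eqref{e:hom}, Poincar\'e duality and Proposition \ref{p:double}, the two coefficients are the intersection numbers
\[
\int_{LG(N,2N)}\sigma_{\la^1}\cdots\sigma_{\la^k}\sigma_{\nu^\vee},\qquad
\int_{Gr(N,2N+1)}\tau_{\wt{\la^1}}\cdots\tau_{\wt{\la^k}}\tau_{\wt{\nu^\vee}} .
\]
Both products have top degree. Now apply Theorem \ref{t:schubert} with $m=k+1$.
\end{proof}

For $I=\{i_1<\cdots<i_r\}$ put $p(I)=(i_r-r,\ldots,i_1-1)$. A triple $(I,J,K)$ of sets of equal size is called a \emph{Horn triple} if $c^{p(K)}_{p(I)p(J)}\neq0$. Combining Theorem \ref{t:main} with the classical results \cite{F, Kly, KT} gives the following.

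\begin{cor}\label{c:horn}
Let $\la,\mu,\nu$ be strict partitions with parts at most $N$ and $|\nu|=|\la|+|\mu|$. The following are equivalent:

$(1)$ $f^\nu_{\la\mu}\neq0$;

$(2)$ $\sum_{k\in K}\wt\nu_k\leq\sum_{i\in I}\wt\la_i+\sum_{j\in J}\wt\mu_j$ for every Horn triple in $\{1,\ldots,N\}$;

$(3)$ there are $N\times N$ Hermitian matrices $A,B$ such that $A$, $B$, $A+B$ have spectra $\wt\la$, $\wt\mu$, $\wt\nu$.

\noindent In particular, $f^\nu_{\la\mu}\neq0$ whenever $(\wt\la,\wt\mu,\wt\nu)$ is a nonnegative real combination of the doubles of triples with nonzero coefficient.
\end{cor}

The last assertion is the form that saturation takes for Schur $Q$-functions. Scaling the strict partitions themselves does not work.

\begin{exmp}\label{x:sat}
Let $\la=\mu=(2,1)$ and $\nu=(3,2,1)$. Then $\wt\la=\wt\mu=(3,3)$ and $\wt\nu=(4,4,4)$. The Horn inequality $\wt\nu_3\leq\wt\la_3+\wt\mu_1$ fails, so $f^\nu_{\la\mu}=0$.

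In three variables, $P_\xi=s_{(2,1)}s_{\xi-(2,1,0)}$ for every strict $\xi$ of length two or three \cite{M}. Hence $f^{(6,4,2)}_{(4,2)(4,2)}$ is the coefficient of $s_{(4,3,2)}$ in $s_{(2,1)}^3$, which is $8$.
\end{exmp}

Together with two earlier theorems, Theorem \ref{t:main} also detects multiplicity one.

\begin{cor}\label{c:one}
We have $f^\nu_{\la\mu}=1$ if and only if $c^{\wt\nu}_{\wt\la\wt\mu}=1$.
\end{cor}
\begin{proof}
Write $f$ and $c$ for the two coefficients. We may assume that $|\nu|=|\la|+|\mu|$, and we take $N$ at least as large as all the parts. By \cite{P}, $f$ counts the points in the intersection of general Schubert cells of types $\la,\mu,\nu^\vee$ in the orthogonal Grassmannian $OG(N,2N+1)$.

By \eqref{e:double}, the cell of type $\la$ lies in the Schubert cell of $Gr(N,2N+1)$ of type $\wt\la$ defined by the same flag. Schubert cells of this Grassmannian defined by general isotropic flags meet transversally \cite{So} (see also \cite{BK2}). Hence $f\leq c$. If $c=1$, Theorem \ref{t:main} now gives $f=1$.

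For the converse we use the following case of the main theorem of \cite{BKR}. Suppose that a product of Schubert classes on a cominuscule flag variety is the class of a point. For each factor, take the irreducible module of the Levi subgroup whose highest weight is the sum of the roots in the conormal space. Then the tensor product of these modules has a one-dimensional space of invariants under the semisimple part of the Levi subgroup.

Apply this to $OG(N+1,2N+2)\cong OG(N,2N+1)$, with Levi subgroup $GL_{N+1}$. The conormal roots for $\la$ are $\varepsilon_j+\varepsilon_k$ with $j<k\leq j+\la_j$, and their sum is the conjugate of $\wt\la$. The space of invariants thus has dimension $c^{\wt\nu'}_{\wt\la'\wt\mu'}=c$. So $f=1$ implies $c=1$.
\end{proof}

\begin{cor}\label{c:poly}
There is a deterministic algorithm that decides whether $f^\nu_{\la\mu}$ is $0$, $1$ or at least $2$, in time polynomial in $n=|\nu|=|\la|+|\mu|$.
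\end{cor}
\begin{proof}
The coefficient $c^{\wt\nu}_{\wt\la\wt\mu}$ counts the lattice points of a hive polytope, which is given by $O(n^2)$ explicit inequalities. The coefficient is nonzero if and only if the polytope is nonempty \cite{KT}. It equals $1$ if and only if the polytope is a single point \cite{KT, KTW}. Both conditions can be tested by linear programming. The claim follows from Theorem \ref{t:main} and Corollary \ref{c:one}.
\end{proof}

Here the size of the input is the number of cells. We make no claim for parts given in binary, as a double can then have exponentially many rows.

The nonzero ordinary coefficients form a semigroup under addition of partitions \cite{F}. This semigroup acts on the nonzero shifted coefficients.

\begin{cor}
Suppose that $f^\nu_{\la\mu}\neq0$ and $c^\gamma_{\alpha\beta}\neq0$, where $l(\alpha)\leq l(\la)$, $l(\beta)\leq l(\mu)$ and $l(\gamma)\leq l(\nu)$. Then $f^{\nu+\gamma}_{\la+\alpha,\mu+\beta}\neq0$.
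\end{cor}
\begin{proof}
Since $l(\alpha)\leq l(\la)$, the double of $\la+\alpha$ is $((\wt\la+\alpha)'+\alpha)'$, and similarly for the other two pairs. Nonvanishing of ordinary coefficients is preserved by addition and by conjugation of all three partitions. Now use Theorem \ref{t:main} in both directions.
\end{proof}

\section{Marked tableaux and tensor products}\label{S:MT}

The coefficient $g_{\xi\la}$ in \eqref{e:fg} counts unshifted marked tableaux of shape $\la$ and weight $\xi$ that satisfy Stembridge's conditions \cite{St}. It is a special shifted Littlewood-Richardson coefficient: if $l=l(\la)$ and $\delta=(l,l-1,\ldots,1)$, then
\begin{align}\label{e:gf}
g_{\xi\la}=f^{\la+\delta}_{\delta\xi};
\end{align}
see \cite{St} or \cite[III.8]{M}. We can therefore say exactly when such tableaux exist.

\begin{thm}\label{t:stembridge}
Let $\xi$ be a strict partition of $n$ and $\la$ a partition of $n$. The following are equivalent:

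$(1)$ $g_{\xi\la}\neq0$;

$(2)$ $c^{\wt\xi}_{\la\la'}\neq0$;

$(3)$ $\sum_{k\in K}\wt\xi_k\leq\sum_{i\in I}\la_i+\sum_{j\in J}\la'_j$ for every Horn triple in $\{1,\ldots,n\}$.

\noindent Moreover, $g_{\xi\la}=1$ if and only if $c^{\wt\xi}_{\la\la'}=1$. Whether $g_{\xi\la}$ is $0$, $1$ or larger can be decided in time polynomial in $n$.
\end{thm}
\begin{proof}
The double of $\delta$ is the $l\times(l+1)$ rectangle. The double of $\la+\delta$ is obtained by attaching $\la$ to the right of this rectangle and $\la'$ below it. The two attached pieces share no row or column, so
\[
s_{\wt{\la+\delta}/\wt\delta}=s_\la s_{\la'},\qquad\text{and hence}\qquad c^{\wt{\la+\delta}}_{\wt\delta\,\wt\xi}=c^{\wt\xi}_{\la\la'} .
\]
By \eqref{e:gf} and Theorem \ref{t:main}, (1) and (2) are equivalent. The equivalence of (2) and (3) is Horn's criterion. The remaining assertions follow from Corollaries \ref{c:one} and \ref{c:poly}, since $|\la+\delta|=O(n^2)$.
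\end{proof}

\begin{exmp}
Let $\xi=(4,3,2)$ and $\la=\la'=(3,3,3)$, so that $\wt\xi=(5,5,5,3)$. Here $\xi$ dominates $\la$, and $\la$ is contained in $\wt\xi$, so neither of these simple tests excludes $\la$. However, $(\{1,4\},\{1,4\},\{3,4\})$ is a Horn triple, and
\[
\wt\xi_3+\wt\xi_4=8>6=\la_1+\la_4+\la'_1+\la'_4 .
\]
Hence $g_{\xi\la}=0$.
\end{exmp}

For $n\geq4$, let $\widehat V^\xi$ be the direct sum of the one or two irreducible spin modules of $\mathfrak S_n$ labelled by $\xi$. The Frobenius characteristic of $\widehat V^{(n)}\otimes\widehat V^\xi$ is a positive multiple of $P_\xi$ \cite{St}. For $\xi$ with two rows this product was decomposed in \cite{JL}. Theorem \ref{t:stembridge} gives its constituents for every $\xi$.

\begin{cor}
The Specht module $S^\la$ occurs in $\widehat V^{(n)}\otimes\widehat V^\xi$ if and only if there are $n\times n$ Hermitian matrices with spectra $\la$ and $\la'$ whose sum has spectrum $\wt\xi$.
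\end{cor}

Finally, let $V(\xi)$, $l(\xi)\leq k$, be the irreducible polynomial modules of the queer Lie superalgebra $\mathfrak q(k)$. Their tensor products are completely reducible, and the character of $V(\xi)$ is a positive multiple of $Q_\xi(x_1,\ldots,x_k)$ \cite{Se}. Recall also that the spin Kostka polynomials satisfy $K^-_{\xi\la}(0)=2^{l(\xi)}g_{\xi\la}$ \cite{JL, WW}. Theorems \ref{t:main} and \ref{t:stembridge} give the following.

\begin{cor}
$(1)$ For strict partitions $\la,\mu,\nu$ of length at most $k$, the module $V(\nu)$ occurs in $V(\la)\otimes V(\mu)$ if and only if $c^{\wt\nu}_{\wt\la\wt\mu}\neq0$.

$(2)$ For $l(\xi),l(\la)\leq k$, the irreducible $\mathfrak{gl}(k)$-module of highest weight $\la$ occurs in $V(\xi)$ if and only if $c^{\wt\xi}_{\la\la'}\neq0$.

$(3)$ The polynomial $K^-_{\xi\la}(t)$ has a nonzero constant term if and only if $c^{\wt\xi}_{\la\la'}\neq0$.
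\end{cor}

\bigskip
\noindent{\bf Table of $(g_{\xi\la},\,c^{\wt\xi}_{\la\la'})$ for $n=6$.}
Both entries are unchanged when $\la$ is replaced by $\la'$, so one partition from each conjugate pair is listed.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|c|}
\hline
$\xi$ & $(6)$ & $(5,1)$ & $(4,2)$ & $(3,2,1)$\\ \hline
$\la\ \backslash\ \wt\xi$ & $(7,1^5)$ & $(6,3,1^3)$ & $(5,4,2,1)$ & $(4^3)$\\ \hline\hline
$(6)$ & $1,1$ & $0,0$ & $0,0$ & $0,0$\\ \hline
$(5,1)$ & $1,1$ & $1,1$ & $0,0$ & $0,0$\\ \hline
$(4,2)$ & $0,0$ & $1,1$ & $1,1$ & $0,0$\\ \hline
$(4,1^2)$ & $1,1$ & $1,1$ & $1,1$ & $0,0$\\ \hline
$(3^2)$ & $0,0$ & $0,0$ & $1,1$ & $0,0$\\ \hline
$(3,2,1)$ & $0,0$ & $1,1$ & $2,4$ & $1,1$\\ \hline
\end{tabular}
\end{center}

\end{document}
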